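\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathtools,amsthm}
\usepackage[margin=2cm,a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\TI}{\Theta_{\mathrm I}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The Painlev\'e I Series\\ and the Enumeration of Plane Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we determine the asymptotics of the number of plane curves of degree $d$ and genus $g$ through $3d-1+g$ general points, uniformly for $g\leq\varepsilon d$. For fixed $g$, this proves the conjecture of Di Francesco and Itzykson in every genus and identifies its constants with the coefficients of the perturbative solution of Painlev\'e~I. We first express the Witten--Kontsevich potential through a formal Riemann--Hilbert problem at the simple turning point. A saddle-point analysis at the double turning point then gives the large genus asymptotics of Givental's formula near a simple critical point, uniformly in the distance to that point. Finally, we show that such a point is the only singularity on the boundary of convergence of the quantum cohomology of the plane.
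\end{abstract}

\tableofcontents

\section{Introduction}

The first Painlev\'e equation
\begin{equation}\label{PI}
\hbar^2\partial_t^2q=6q^2+t
\end{equation}
has, on each branch of $t=-6\tau^2$, exactly one power series solution with leading term $\tau$. It is $\hat q=\sum_{g\geq0}c_g\tau^{1-5g}\hbar^{2g}$, where
\begin{equation}\label{cg}
c_0=1,\qquad c_g=\frac{(5g-6)(5g-4)}{1728}\,c_{g-1}-\frac12\sum_{j=1}^{g-1}c_jc_{g-j}.
\end{equation}
This series diverges, and its Borel sums are the tritronqu\'ee solutions, whose Stokes data were computed by Kapaev \cite{Kapaev}. Alameddine, Marchal, Nikolaev and Orantin \cite{AMNO} recently obtained these data by exact WKB analysis. They showed that the wave matrix jumps only along the three Stokes curves of the simple turning point, and not at the double one. The six Painlev\'e equations are treated in \cite{Six}.

\medskip

Much of the interest in $\hat q$ comes from its expected universality: it should describe a generic genus expansion near a critical point. This is known in fixed genus for maps \cite{BGR}, Weil--Petersson volumes \cite{MZ} and Hurwitz numbers \cite{DYZ}. Here we prove it, uniformly in the genus, for a classical problem whose genus expansion is not known to be governed by a Lax pair of finite rank. Let $N_{g,d}$ be the number of irreducible complex plane curves of degree $d$ and geometric genus $g$ through $3d-1+g$ general points. Di Francesco and Itzykson \cite{DI} conjectured that there are constants $x_0$ and $a_g>0$ with
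\begin{equation}\label{DFI}
\frac{N_{g,d}}{(3d-1+g)!}\sim a_g\,d^{\frac{5g-7}{2}}e^{-dx_0},\qquad d\to\infty,
\end{equation}
for every fixed $g$; see also \cite{Zinger}. The cases $g=0,1$ are established in \cite{DI,Zinger,GT}. We are not aware of a proof for $g\geq2$, nor of an asymptotic equivalent in which $g$ grows proportionally to $d$.

Our main result, Theorem~\ref{thm:main}, gives both. It proves \eqref{DFI} in every genus, with
\begin{equation}\label{ag}
a_g=-\frac{2\kappa\,c_g}{\Gamma\!\left(\frac{5g-1}{2}\right)}\left(\frac{18}{\kappa}\right)^{g},
\end{equation}
where $x_0$ and $\kappa>0$ are determined by the rational curves alone. It also provides $\varepsilon>0$ and real-analytic functions $f,\ell$, with $f(0)=0$ and $\ell(0)=1$, such that
\begin{equation}\label{uniform}
\frac{N_{g,d}}{(3d-1+g)!}=a_g\,d^{\frac{5g-7}{2}}e^{-dx_0}\,e^{\nu f(\theta)}\,\ell(\theta)\left(1+O(d^{-1/2})\right),
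\qquad \nu=\tfrac52(g-1),\quad \theta=\sqrt{\nu/d},
\end{equation}
uniformly for $2\leq g\leq\varepsilon d$. The constant $\varepsilon$ is small, and we do not compute it.

\medskip

The main difficulty is the uniformity in $g$. The formula of Givental and Teleman \cite{Givental,Teleman} writes the genus $g$ potential as a sum over graphs, whose vertices are derivatives of the Witten--Kontsevich potential. At a critical point one parameter $h$ vanishes. For fixed $g$ the most singular term is explicit, and \eqref{DFI} follows once the genus zero singularity is understood. When $g$ is proportional to $d$, however, the relevant values of $h$ stay away from zero. Corrections of relative size $h$ are then raised to a power of order $g$, and they have no definite sign. We therefore need the exact exponential rate and the exact power of $g$, for complex $h$. Theorem~\ref{thm:genus} supplies them for any semisimple theory whose $R$-matrix is of factorial type.

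Its proof starts from the geometry found in \cite{AMNO}. We keep only the Airy problem at the simple turning point, but allow an arbitrary analytic phase. The double turning point, which carries no jump, reappears as the saddle point that governs the high-order coefficients of this problem. A counting argument then shows that only graphs with one vertex contribute at leading order.

\medskip

The closest earlier results on large genus are the following. Borot, Eynard and Giacchetto \cite{BEG} proved factorial upper bounds for topological recursion, without the exact rate. Sharp asymptotics are known for $\psi$-class intersection numbers \cite{Aggarwal,EGGGL}. Uniform asymptotics of Weil--Petersson volumes, in which Kapaev's multiplier also enters, are given in \cite{WP}. In those two problems the $R$-matrix is trivial and there is no sum over graphs. For triangulations of genus proportional to their size, Budzinski and Louf \cite{BL} found the exponential growth rate. We borrow the Airy parametrix from \cite{DKMVZ}, and from \cite{Bender} the principle that one factor dominates in a product of factorially divergent series.

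\medskip

Section~\ref{sec:setup} recalls the potentials that we use, and Section~\ref{sec:formal} constructs the formal wave matrix. Section~\ref{sec:genus} proves the large genus theorem. Section~\ref{sec:P2} locates the critical point of $\mathbb P^2$, and Section~\ref{sec:count} derives \eqref{uniform}. Three technical proofs are placed in the appendices.

\section{The Painlev\'e I phase and semisimple theories}\label{sec:setup}

\subsection{Conventions}

The letters $C,c$ denote positive constants which may change from line to line. They never depend on a genus or on a number of insertions. A pair $(g,n)$ is \emph{stable} if $X\coloneqq2g-2+n\geq1$. In that case $n\leq3X$. For an odd series $\phi=\sum_k\phi_kz^{2k+1}$ we put $\|\phi\|_r=\sum_k|\phi_k|r^{2k+1}$. We use the analogous weighted $\ell^1$ norm for series in two variables.

\subsection{The Witten--Kontsevich potential}

Let $F_g(t_0,t_1,\dots)$ be the generating series of the intersection numbers $\langle\tau_{k_1}\cdots\tau_{k_n}\rangle_g$, and write $\partial_k=\partial/\partial t_k$. These numbers are nonnegative and satisfy the string and dilaton equations. By the Witten--Kontsevich theorem \cite{Kontsevich}, $u=\sum_g\hbar^{2g}\partial_0^2F_g$ is the unique formal solution of
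\begin{equation}\label{KdV}
\hbar\,\partial_kL=\frac{[(L^{k+\frac12})_+,L]}{(2k+1)!!},\qquad L=\hbar^2\partial_0^2+2u,\qquad u(t_0,0,0,\dots)=t_0.
\end{equation}
We encode the times in the \emph{phase}
\[
\Theta(z)=\frac{z^3}{3}-\sum_{k\geq0}t_k\frac{z^{2k+1}}{(2k+1)!!},\qquad h\coloneqq1-t_1,
\]
and denote by $F_g^{(n)}(\Theta)$ the $n$-th differential of $F_g$ with respect to $\Theta$. A phase is \emph{centred} if $t_0=0$. For a centred phase with $h\neq0$ and stable $(g,n)$, the dilaton equation gives the finite sum
\begin{equation}\label{vertex}
\partial_{k_1}\cdots\partial_{k_n}F_g=\sum_{m\geq0}\frac{h^{-X-m}}{m!}\sum_{l_1,\dots,l_m\geq2}\langle\tau_{k_1}\cdots\tau_{k_n}\tau_{l_1}\cdots\tau_{l_m}\rangle_g\,t_{l_1}\cdots t_{l_m}.
\end{equation}
Together with the dimension constraint, this implies that for $a,\rho\neq0$
\begin{equation}\label{scaling}
F_g^{(n)}(\Theta)[\phi_1,\dots,\phi_n]=a^{-X}F_g^{(n)}\bigl(a^{-1}\Theta(\rho\,\cdot)\bigr)[\phi_1(\rho\,\cdot),\dots,\phi_n(\rho\,\cdot)].
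\end{equation}

A general phase is reduced to a centred one by the formulas of Itzykson and Zuber \cite{IZ}. Put $I_j=\sum_nt_{j+n}v^n/n!$, where $v$ is the small solution of $v=I_0$, and define the \emph{recentred phase}
\[
\widetilde\Theta(w)=\frac{w^3}{3}-\sum_{j\geq1}I_j\frac{w^{2j+1}}{(2j+1)!!}.
\]
It is the part with nonnegative powers of the Laurent expansion of $\Theta(\sqrt{w^2+2v})$ in $|w|^2>2|v|$. One has $\partial_0I_j=I_{j+1}/(1-I_1)$ for $j\geq1$, $\partial_0^2F_0=v$, and
\begin{equation}\label{IZ}
F_0=\frac12\int_0^v\Bigl(s-\sum_k\frac{t_ks^k}{k!}\Bigr)^2ds,\qquad F_1=-\frac{\log(1-I_1)}{24},\qquad F_g(\Theta)=F_g(\widetilde\Theta)\quad(g\geq2).
\end{equation}
In particular $\partial_0F_g(\Theta)=(\partial_0F_g)(\widetilde\Theta)$ for $g\geq1$. For a quintic phase the string equation is \eqref{PI} up to scaling, and \cite{IZ} gives, for $g\geq2$,
\begin{equation}\label{gamma}
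F_g\Bigl(\frac{hz^3}{3}-\frac{bz^5}{15}\Bigr)=\gamma_g\Bigl(\frac{b^3}{h^5}\Bigr)^{g-1},\qquad \gamma_g\coloneqq-\frac{144^g\,c_g}{(5g-5)(5g-3)}>0.
\end{equation}
For example, $\gamma_2=7/1440$. We call
\[
\TI(z)=\frac{z^3}{3}-\frac{z^5}{5}
\]
the \emph{Painlev\'e I phase}. It is a rescaling of the action of \cite{AMNO}. The simple turning point is $z=0$, and the double turning point is $z^2=1$.

\subsection{The Givental sum}

\begin{definition}[Givental sum]
Let $\Theta_1,\dots,\Theta_N$ be centred phases with $h_i\neq0$. Let $B_{ij}(z,z')=B_{ji}(z',z)$ be series which are odd in each variable. For $g\geq2$, consider the connected stable graphs $G$ of genus $g$ without legs, with their vertices coloured by $\{1,\dots,N\}$. Place $F^{(n_v)}_{g_v}(\Theta_i)$ at a vertex of genus $g_v$, valence $n_v$ and colour $i$. Place $B_{ij}$ on an edge joining the colours $i$ and $j$, and contract. The \emph{Givental sum} $\mathcal F_g$ is the sum of these contractions over graphs and colourings, with weights $1/|\mathrm{Aut}\,G|$.
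\end{definition}

We use the reconstruction theorem \cite{Givental,Teleman} in the form stated in \cite{PPZ}. Consider a homogeneous cohomological field theory with unit $\mathbf 1$, pairing $(\cdot,\cdot)$ and grading operator $\mu$. Suppose that the operator $\mathcal U$ of multiplication by the Euler field has distinct eigenvalues. Let $e_1,\dots,e_N$ be an orthonormal eigenbasis, and define $R(\zeta)=\sum_kR_k\zeta^k$ by
\begin{equation}\label{R}
R_0=I,\qquad [R_{k+1},\mathcal U]=(k+\mu)R_k.
\end{equation}
In this basis put
\[
\sum_kh_{i,k}\zeta^k=(e_i,R^{-1}(\zeta)\mathbf 1),\qquad \sum_{k,l}V_{kl}\zeta^k\zeta'^l=\frac{I-R^{-1}(\zeta)R^{-1}(\zeta')^{\mathsf T}}{\zeta+\zeta'}.
\]
Then the genus $g$ potential is the Givental sum of
\begin{equation}\label{data}
\Theta_i(z)=\sum_kh_{i,k}\frac{z^{2k+3}}{(2k+3)!!},\qquad B_{ij}(z,z')=\sum_{k,l}(V_{kl})_{ij}\frac{z^{2k+1}z'^{\,2l+1}}{(2k+1)!!\,(2l+1)!!}.
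\end{equation}
Here $h_i=h_{i,0}=(e_i,\mathbf 1)$. Derivatives of the potentials, in every stable range, are given by the same sum over graphs with legs. A leg in the direction $\alpha$ carries $R^{-1}(\psi)\alpha$.

\begin{remark}\label{rem:R}
The matrix $\mu$ is antisymmetric in the basis $(e_i)$. Hence \eqref{R} determines the off-diagonal part of $R_{k+1}$ from $R_k$, and its diagonal part from its off-diagonal part. This gives $\|R_k\|\leq C^kk!$, and $R^{-1}(\zeta)=R(-\zeta)^{\mathsf T}$ obeys the same bound. The series \eqref{data} therefore converge near the origin. They depend holomorphically on $\mathcal U$, with locally uniform radius and bounds, as long as the eigenvalues remain distinct. This stays true where some $h_i$ vanishes.
\end{remark}

\section{The formal wave matrix}\label{sec:formal}

The asymptotic expansions of the Airy function and its derivative involve the series
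\[
\mathsf a(s)=\sum_{k\geq0}\alpha_ks^k,\qquad \mathsf b(s)=-\sum_{k\geq0}\frac{6k+1}{6k-1}\alpha_ks^k,\qquad \alpha_k=\frac{\Gamma(3k+\frac12)}{54^kk!\,\Gamma(k+\frac12)}.
\]
Stirling's formula gives $\alpha_k=\frac{\Gamma(k)}{2\pi\,2^k}(1+O(1/k))$. Let $\Theta$ be a centred phase with $h\neq0$. Using the even and odd parts of these series, set
\begin{equation}\label{J}
J=\begin{pmatrix}\mathsf a_{\rm ev}(s)&z^{-1}\mathsf a_{\rm odd}(s)\\ z\,\mathsf b_{\rm odd}(s)&\mathsf b_{\rm ev}(s)\end{pmatrix}_{s=\hbar/\Theta(z)}=I+\sum_{k\geq1}J_k\hbar^k.
\end{equation}
Each $J_k$ is a Laurent series in $\lambda=z^2$. We consider the formal Riemann--Hilbert problem
\[
Y_-=Y_+J,\qquad Y_\pm=I+\sum_{k\geq1}Y_{\pm,k}\hbar^k,
\]
where $Y_{+,k}$ is regular at $\lambda=0$ and $Y_{-,k}$ is a polynomial in $\lambda^{-1}$ without constant term. Its unique solution is obtained by splitting the right-hand side of
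\begin{equation}\label{Yrec}
Y_{-,k}-Y_{+,k}=J_k+\sum_{j=1}^{k-1}Y_{+,k-j}J_j
\end{equation}
into its polar and regular parts.

\begin{proposition}[Recovery of the potential]\label{prop:RH}
For every $g\geq1$,
\[
\partial_0F_g(\Theta)=\operatorname*{Res}_{\lambda=0}\,(Y_{-,2g-1})_{12}\,d\lambda .
\]
\end{proposition}

\begin{proof}
See Appendix~\ref{app:RH}.
\end{proof}

\section{Large genus asymptotics}\label{sec:genus}

\subsection{One vertex}

For a centred phase close to $\TI$ in $\|\cdot\|_2$, let $z_*$ be the zero of $\Theta'$ near $1$, and define the \emph{action} $A=2\Theta(z_*)$. At $\TI$ one has $A=4/15$ and $\Theta''(z_*)=-2$.

By the implicit function theorem and Cauchy's formula on $|w|=3$, recentring maps a small $\|\cdot\|_4$-ball about $\TI$ holomorphically into a small $\|\cdot\|_2$-ball. We set $A(\Theta)=A(\widetilde\Theta)$ on the former ball. By \eqref{IZ}, all the $F_g$ are holomorphic there. At a centred phase, a variation $\phi$ changes $\widetilde\Theta(w)$ by $\phi(w)$ plus a multiple of $\Theta'(w)/w$. Therefore
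\begin{equation}\label{dA}
A'(\Theta)[\phi]=2\phi(z_*).
\end{equation}

\begin{proposition}[Asymptotics near the Painlev\'e I phase]\label{prop:WK}
There are $\eta>0$ and a bounded holomorphic function $S$ on the ball $\|\Theta-\TI\|_4<\eta$ such that, uniformly on this ball and for $g\geq2$,
\[
F_g(\Theta)=\Gamma\bigl(2g-\tfrac52\bigr)A^{\frac52-2g}\bigl(S+O(g^{-1/2})\bigr).
\]
For centred $\Theta$ one has $S=\bigl(4\pi^{3/2}z_*\sqrt{-\Theta''(z_*)}\bigr)^{-1}$.
\end{proposition}

\begin{proof}
See Appendix~\ref{app:WK}.
\end{proof}

Taking $\Theta=\TI$ and using \eqref{gamma}, we obtain
\begin{equation}\label{gammaasy}
\gamma_g\Bigl(\frac{48}{25}\Bigr)^{g-1}=\frac{\Gamma(2g-\frac52)}{2\sqrt{30}\,\pi^{3/2}}\bigl(1+O(g^{-1/2})\bigr).
\end{equation}
This is the known large-order behaviour of $c_g$, with the Stokes constant of \cite{Kapaev}.

\begin{lemma}[Derivatives of all orders]\label{lem:vertex}
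Let $\Theta$ be centred with $\|\Theta-\TI\|_4\leq\eta/2$, let $(g,n)$ be stable, and let $\|\phi_j\|_4\leq1$. Then
\begin{equation}\label{vertexasy}
F_g^{(n)}(\Theta)[\phi_1,\dots,\phi_n]=\Gamma\bigl(X-\tfrac12\bigr)A^{\frac12-X}\Bigl\{S\prod_{j=1}^n\bigl(-2\phi_j(z_*)\bigr)+O\bigl(C^{n+1}X^{-1/2}\bigr)\Bigr\}.
\end{equation}
In particular,
\begin{equation}\label{vertexbound}
\|F_g^{(n)}(\Theta)\|\leq C^{n+1}\,\Gamma\bigl(X-\tfrac12\bigr)|A|^{-X}.
\end{equation}
\end{lemma}

\begin{proof}
The case $n=0$ is Proposition~\ref{prop:WK}, so let $n\geq1$. We first prove \eqref{vertexbound}. For $r<\eta/2$, Cauchy's formula bounds $\|F_g^{(n)}\|$ by $(n/r)^n$ times the supremum of $|F_g|$ on the ball of radius $r$ about $\Theta$. If $g\leq1$, then $n-2\leq X\leq n$ and a fixed $r$ suffices. If $g\geq2$, put $k=2g-2$ and $r=\eta n/(4X)$. By Proposition~\ref{prop:WK}, the supremum is at most $C\,\Gamma(k-\frac12)|A|^{-k}e^{Ckr}$. Since $kr\leq\eta n$ and $X^n\Gamma(k-\frac12)\leq C^n\Gamma(X-\frac12)$, the bound follows.

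If $X$ is bounded or $n\geq\log X$, then \eqref{vertexasy} follows from \eqref{vertexbound} by enlarging $C$. Otherwise $k\geq X/2$. For $|s_j|\leq1$, Proposition~\ref{prop:WK} and \eqref{dA} give
\[
F_g\Bigl(\Theta+\frac1k\sum_js_j\phi_j\Bigr)=\Gamma\bigl(k-\tfrac12\bigr)A^{\frac12-k}\Bigl\{S\exp\Bigl(-\frac2A\sum_js_j\phi_j(z_*)\Bigr)+O\bigl(C^{n+1}k^{-1/2}\bigr)\Bigr\}.
\]
Extract the coefficient of $s_1\cdots s_n$ by Cauchy's formula, and use $k^n\Gamma(k-\frac12)=\Gamma(X-\frac12)(1+O(n^2/k))$.
\end{proof}

\subsection{The sum over graphs}

For a vertex $v$ of a stable graph without legs, write $X_v=2g_v-2+n_v$. These integers add up to $2g-2$.

\begin{lemma}[Graphs with several vertices]\label{lem:graphs}
Let $g\geq2$ and $X=2g-2$. The connected stable graphs of genus $g$ without legs, with $E$ edges and at least two vertices, satisfy
\[
\sum_G\frac{1}{|\mathrm{Aut}\,G|}\prod_v\Gamma\bigl(X_v-\tfrac12\bigr)\leq\frac{C^E}{X}\,\Gamma\bigl(X-\tfrac12\bigr).
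\]
\end{lemma}

\begin{proof}
See Appendix~\ref{app:graphs}.
\end{proof}

\begin{theorem}[Large genus asymptotics near a simple critical point]\label{thm:genus}
Fix $N$ and $r,M>0$. Suppose that the $\Theta_i$ and $B_{ij}$ are holomorphic and bounded by $M$ for $|z|,|z'|<r$, and that $|h_i|\geq1/M$ for $i\geq2$. Write
\[
\Theta_1(z)=\frac{hz^3}{3}-\frac{bz^5}{15}+O(z^7).
\]
There are $h_0,C>0$, depending only on $N,r,M$, such that the following hold for all $g\geq2$.
\begin{enumerate}
\item[(a)] If $|h|\geq1/M$, then $|\mathcal F_g|\leq C^g(2g)!$.
\item[(b)] Suppose that $|b|\geq1/M$ and $0<|h|\leq h_0$. Let $\pm z_*$ be the zeros of $\Theta_1'$ with $z_*^2=\frac{3h}{b}(1+O(h))$, and put
\[
A=2\Theta_1(z_*),\qquad \Lambda=\Bigl(\frac{15A}{-2z_*^2\,\Theta_1''(z_*)}\Bigr)^{1/2}e^{2B_{11}(z_*,z_*)}.
\]
Then $A^2=\frac{48h^5}{25b^3}(1+O(h))$ and $\Lambda=1+O(h)$ are holomorphic functions of the data, and
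\begin{equation}\label{genus}
\mathcal F_g=\gamma_g\Bigl(\frac{48}{25A^2}\Bigr)^{g-1}\bigl(\Lambda+\epsilon_g\bigr),\qquad |\epsilon_g|\leq C|h|\,g^{-1/2}.
\end{equation}
\end{enumerate}
\end{theorem}

Part (a) is a bound of the type proved in \cite{BEG}. In part (b), the limit $h\to0$ is the double scaling limit to Painlev\'e~I. The limit $g\to\infty$ shows that the Borel transform of the genus expansion has radius of convergence exactly $|A|$.

\begin{proof}
\emph{Step 1. Regular colours.} Let $|h_i|\geq1/M$. For a small fixed $\rho'$ we have
\[
\frac{\Theta_i(\rho'z)}{h_i\rho'^3}=\frac{z^3}{3}+\sum_{k\geq2}\phi_kz^{2k+1},\qquad \sum_{k\geq2}|\phi_k|4^{2k+1}\leq\frac\eta2 .
\]
The coefficients in \eqref{vertex} are nonnegative. The derivatives of $F_g$ at this phase are therefore dominated, coefficient by coefficient, by those at $\TI-\sum_k|\phi_k|z^{2k+1}$. By \eqref{scaling} and \eqref{vertexbound}, a vertex of colour $i$ has norm at most $C^{X_v}\Gamma(X_v-\frac12)$ on rescaled arguments. The rescaled edge kernels have bounded norm. Since $E\leq3g-3$, Lemma~\ref{lem:graphs} now proves (a).

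\smallskip
\emph{Step 2. The critical colour.} Under the hypotheses of (b), put $\rho^2=3h/b$. Then
\[
\frac{\Theta_1(\rho z)}{h\rho^3}=\TI(z)+O(h)\quad\text{in }\|\cdot\|_4 .
\]
The left-hand side is holomorphic in the data, also at $h=0$. This gives the assertions about $z_*$, $A^2$ and $\Lambda$, and shows that $|A|$ is comparable to $|\rho|^5$.

The kernels are odd, so rescaling produces a factor $O(\rho)$ for each half-edge of colour $1$. By \eqref{scaling} and \eqref{vertexbound}, a vertex of colour $1$ together with these factors contributes at most
\begin{equation}\label{vb}
C\,(C|\rho|)^{n_v}\,\Gamma\bigl(X_v-\tfrac12\bigr)|A|^{-X_v}.
\end{equation}
For small $\rho$ we have $(C|A|)^{X_v}\leq|\rho|^{4X_v}\leq|\rho|^{n_v+X_v}$. By Step~1, a vertex of another colour therefore satisfies \eqref{vb} with an additional factor $|\rho|^{X_v}$.

\smallskip
\emph{Step 3. Summation.} Put $X=2g-2$. A graph with $E$ edges has at most $E+1$ vertices. By Lemma~\ref{lem:graphs}, the graphs with several vertices contribute at most
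\[
\frac{C}{X}\,\Gamma\bigl(X-\tfrac12\bigr)|A|^{-X}\sum_{E\geq1}(C|\rho|^2)^E,
\]
and this series converges if $h_0$ is small. The graphs with one vertex, of colour $i\geq2$, contribute $O(|\rho|^X\Gamma(X-\frac12)|A|^{-X})$.

There remain the graphs with one vertex of colour $1$ and $E\leq g$ loops. Their weight is $1/(2^EE!)$, and their vertex has $X_v=X$. By \eqref{vertexasy}, each loop contributes $4B_{11}(z_*,z_*)$ to the main term, and the errors are summable in $E$. Inserting the value of $S$, we obtain
\[
\mathcal F_g=\frac{\Gamma(2g-\frac52)}{2\sqrt{30}\,\pi^{3/2}}A^{2-2g}\bigl(\Lambda+O(g^{-1/2})\bigr).
\]
By \eqref{gammaasy} and $\gamma_g>0$, this is \eqref{genus} with $\epsilon_g=O(g^{-1/2})$.

\smallskip
\emph{Step 4. The factor $h$.} Vary $h$ in the punctured disc, keeping the other data fixed. The function $\epsilon_g$ is holomorphic and $O(g^{-1/2})$. As $h\to0$, the bounds of Step~2 show that only the edgeless graph of colour $1$ survives in $\mathcal F_gA^{2g-2}$. Its limit is $F_g(\TI)(4/15)^{2g-2}=\gamma_g(48/25)^{g-1}$. Hence $\epsilon_g\to0$, and the Schwarz lemma completes the proof.
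\end{proof}

\section{The critical point of the projective plane}\label{sec:P2}

The numbers $N_{g,d}$ are Gromov--Witten invariants of $\mathbb P^2$ \cite{Vakil}. Let $y_0,y_1,y_2$ be the coordinates associated with the basis $\mathbf 1,H,H^2$ of its cohomology. The genus $g$ potential is
\[
\sum_{d\geq1}N_{g,d}\frac{y_2^{3d-1+g}}{(3d-1+g)!}e^{dy_1},
\]
plus the classical terms $\frac12(y_0^2y_2+y_0y_1^2)$ in genus $0$ and $-y_1/8$ in genus $1$. We work on the line $(y_0,y_1,y_2)=(0,x,1)$ and set
\[
\Phi_g(x)=\sum_{d\geq1}\frac{N_{g,d}}{(3d-1+g)!}e^{dx},\qquad \Phi=\Phi_0.
\]

\subsection{Genus zero}

The series $\Phi$ has positive coefficients and converges for $\Re x\ll0$. The associativity equation reads \cite{KM,DI}
\begin{equation}\label{WDVV}
D\,\Phi'''=K,\qquad D=27+2\Phi'-3\Phi'',\qquad K=6\Phi-33\Phi'+54\Phi''+(\Phi'')^2.
\end{equation}
Let $x_0$ be the abscissa of convergence, and put
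\[
\sigma=(x_0-x)^{1/2},\qquad \Pi=\{\Re x\leq x_0\}\setminus(x_0+2\pi i\mathbb Z).
\]
The next lemma is known \cite{DI,Zinger}; we include its short proof.

\begin{lemma}[The genus zero singularity]\label{lem:zero}
The number $x_0$ is finite. The function $\Phi$ extends holomorphically to a neighbourhood of $\Pi$, on which $D\neq0$. Near $x_0$, the functions $\Phi,\Phi',\Phi''$ are holomorphic in $\sigma$. With $\kappa=\sqrt{K(x_0)/6}>0$,
\[
\Phi'''=\frac{\kappa}{\sigma}+O(1),\qquad \Phi''''=\frac{\kappa}{2\sigma^3}+O(\sigma^{-1}),\qquad D=6\kappa\sigma+O(\sigma^2).
\]
\end{lemma}

\begin{proof}
The series $\Phi'''$, $K$ and $27-D$ have positive coefficients. By \eqref{WDVV}, $D>0$ for real $x<x_0$. Thus $x_0$ is finite and $\Phi''$ converges absolutely on $\Re x=x_0$. If $D(x_0)$ were nonzero, \eqref{WDVV} would continue $\Phi$ past $x_0$, contradicting Pringsheim's theorem. Hence $D(x_0)=0$. Positivity then gives $\Re D>0$ on $\Pi$, and \eqref{WDVV} provides the continuation there.

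Near $x_0$, take $P=\Phi''$ as independent variable. The system for $(x,\Phi,\Phi')$ is then $\frac{d}{dP}(x,\Phi,\Phi')=\frac DK(1,\Phi',P)$, which is regular. It gives $x_0-x=\frac{3}{2K(x_0)}(P-P(x_0))^2+\cdots$, and the remaining claims follow by inversion.
\end{proof}

\subsection{The canonical data}

The Euler field is $\mathcal E=y_0\partial_{y_0}+3\partial_{y_1}-y_2\partial_{y_2}$. On our line, multiplication by $\mathcal E$ has the matrix
\[
\mathcal U=\begin{pmatrix}0&6\Phi''-2\Phi'&27\Phi''-27\Phi'+6\Phi\\ 3&\Phi''&6\Phi''-2\Phi'\\ -1&3&0\end{pmatrix}.
\]
It involves no third derivative, so it is holomorphic in $\sigma$ near $\sigma=0$.

\begin{lemma}[Simplicity of the critical point]\label{lem:canonical}
The eigenvalues of $\mathcal U$ are distinct on $\Pi$ and at $\sigma=0$. The functions $h_i$ do not vanish on $\Pi$. At $\sigma=0$, exactly one of them, say $h=h_1$, vanishes, and its zero in $\sigma$ is simple.
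\end{lemma}

\begin{proof}
Let $\Delta=\prod_{i<j}(u_i-u_j)^2$ be the discriminant of $\mathcal U$. For $\Re x\ll0$ it equals $-3^9e^{2x}(1+O(e^x))$. There the eigenvalues $u_i$ are canonical coordinates, in which $\mathbf 1$, $\mathcal E$ and $\mathcal E\circ\mathcal E$ are the vector fields $\sum_iu_i^k\partial_{u_i}$ for $k=0,1,2$ \cite{Dubrovin}. They act on $\log\Delta$ with the results $0$, $6$ and $4\operatorname{tr}\mathcal U=4\Phi''$. From the matrix $\mathcal U$ we read off
\begin{equation}\label{E2}
\mathcal E=3H-H^2,\qquad 9\,\mathcal E+\mathcal E\circ\mathcal E\equiv D\,H\pmod{\mathbf 1}.
\end{equation}
Consequently
\[
\partial_x\Delta=\frac{54+4\Phi''}{D}\,\Delta .
\]
This linear equation is regular on $\Pi$ by Lemma~\ref{lem:zero}. In the variable $\sigma$ it is also regular at $\sigma=0$, because $\sigma/D$ is holomorphic. Hence $\Delta$ has no zero at these points.

Since $\mathcal U$ is self-adjoint, it has an orthonormal eigenbasis which is locally holomorphic, in $x$ or in $\sigma$ respectively. By \eqref{E2}, the determinant of $(\mathbf 1,\mathcal U\mathbf 1,\mathcal U^2\mathbf 1)$ in the basis $\mathbf 1,H,H^2$ is $D$. In the eigenbasis it is a Vandermonde determinant times $h_1h_2h_3$. The pairing has determinant $-1$, so
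\[
D^2=-(h_1h_2h_3)^2\Delta .
\]
The conclusions now follow from the zeros of $D$.
\end{proof}

\begin{proposition}[The potentials of higher genus]\label{prop:P2}
All the $\Phi_g$ extend holomorphically to a common neighbourhood of $\Pi$. On its compact subsets, $|\Phi_g|\leq C^g(2g)!$ for $g\geq2$. Near $x_0$ one has $\Phi_1'=\frac{1}{48}\sigma^{-2}+O(\sigma^{-1})$.

Moreover, there are functions $\chi,\Lambda$, holomorphic for $|\sigma|\leq\sigma_0$ and real for real $\sigma$, with $\chi(0)=0$ and $\Lambda(0)=1$, such that
\begin{equation}\label{Phig}
\Phi_g=\gamma_g(8\kappa)^{1-g}\bigl(\sigma^2e^{\chi(\sigma)}\bigr)^{-\frac52(g-1)}\bigl(\Lambda(\sigma)+O(|\sigma|g^{-1/2})\bigr)
\end{equation}
uniformly for $g\geq2$ and $0<|\sigma|\leq\sigma_0$.
\end{proposition}

\begin{proof}
By homogeneity and Lemma~\ref{lem:canonical}, the eigenvalues are distinct and the $h_i$ are nonzero for $y_0=0$ and $|y_2^3e^{y_1}|<e^{x_0}$. This includes $y_2=0$, where the eigenvalues are the cube roots of $27e^{y_1}$. The Givental sum does not depend on the order and signs of the $e_i$, so it is holomorphic on this domain. By the reconstruction theorem, its Taylor series in $y_2$ is the Gromov--Witten potential. Hence $\Phi_g$ converges for $\Re x<x_0$ and equals the Givental sum. The same applies to $\Phi_1'$, with one leg. The continuation and the bound follow from Remark~\ref{rem:R}, Lemma~\ref{lem:canonical} and Theorem~\ref{thm:genus}(a).

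Near $\sigma=0$ the data \eqref{data} are holomorphic in $\sigma$. Put $p=(e_1,H)$, and define $b$ as in Theorem~\ref{thm:genus}. We apply the formula with legs $H$, in genus $0$ and $1$. By \eqref{vertex}, the most singular terms in $h$ are
\[
\Phi'''=\frac{p^3}{h}+O(1),\qquad \Phi''''=\frac{p^4b}{h^3}+O(h^{-2}),\qquad \Phi_1'=\frac{pb}{24h^2}+O(h^{-1}).
\]
Comparison with Lemma~\ref{lem:zero} shows that $p$ and $b$ are nonzero at $\sigma=0$. Up to factors $1+O(\sigma)$, it also gives
\[
\frac{pb}{h^2}=\frac{\Phi''''}{\Phi'''}=\frac{1}{2\sigma^2},\qquad \frac{b^3}{h^5}=\frac{(\Phi'''')^3}{(\Phi''')^4}=\frac{1}{8\kappa\sigma^5}.
\]
The first identity proves the claim in genus $1$. By the second, we may define $\chi$ through
\begin{equation}\label{chi}
\tfrac{25}{48}A^2=8\kappa\,\sigma^5e^{\frac52\chi(\sigma)},\qquad\chi(0)=0 .
\end{equation}
Then \eqref{Phig} is Theorem~\ref{thm:genus}(b). For $\sigma>0$ all the $\Phi_g$ are positive. Letting $g\to\infty$ in $\Phi_{g+1}/\Phi_g$ shows that $\chi$ is real there, and then \eqref{Phig} shows that $\Lambda$ is real.
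\end{proof}

\section{The number of plane curves}\label{sec:count}

For small $\theta$, let $\beta=\beta(\theta)=1+O(\theta)$ be the real-analytic solution of
\[
\beta=1+\tfrac12\sigma_*\chi'(\sigma_*),\qquad \sigma_*=\theta\sqrt\beta .
\]
Set
\begin{equation}\label{Psi}
\Psi(\zeta)=\beta(\zeta-1)-\log\zeta-\chi(\sigma_*\sqrt\zeta)+\chi(\sigma_*),
\end{equation}
so that $\Psi(1)=\Psi'(1)=0$ and $m\coloneqq\Psi''(1)=1+O(\theta)$. Finally, define
\begin{equation}\label{fl}
f(\theta)=\beta-1-\log\beta-\chi(\sigma_*),\qquad \ell(\theta)=\beta\,m^{-1/2}\Lambda(\sigma_*).
\end{equation}

\begin{theorem}[Uniform asymptotics of the number of plane curves]\label{thm:main}
Let $x_0$ and $\kappa$ be as in Lemma~\ref{lem:zero}, and define $a_g>0$ by \eqref{ag}.
\begin{enumerate}
\item[(i)] For every fixed $g\geq0$,
\[
\frac{N_{g,d}}{(3d-1+g)!}=a_g\,d^{\frac{5g-7}{2}}e^{-dx_0}\bigl(1+O(d^{-1/2})\bigr).
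\]
\item[(ii)] There is $\varepsilon>0$ such that \eqref{uniform} holds uniformly for $2\leq g\leq\varepsilon d$, with the functions $f$ and $\ell$ of \eqref{fl}.
\end{enumerate}
\end{theorem}

\begin{proof}
For $g=0,1$, part (i) follows from the expansions of $\Phi'''$ and $\Phi_1'$ by the transfer theorem of \cite{FO}. It gives $a_0=\kappa/\sqrt\pi$ and $a_1=1/48$, in agreement with \eqref{ag}. For $g\geq2$, part (i) follows from (ii), which we now prove. Put
\[
\nu=\tfrac52(g-1),\qquad \theta^2=\nu/d,\qquad Q_g=\gamma_g(8\kappa)^{1-g}.
\]
By \eqref{gamma}, $Q_g/\Gamma(\nu)=a_g$. By \eqref{gammaasy}, $Q_g\geq c^g(2g)!$.

\smallskip
\emph{Step 1. The contour.} With $s=x_0-x=\sigma^2$, Cauchy's formula reads
\[
\frac{N_{g,d}\,e^{dx_0}}{(3d-1+g)!}=\frac{1}{2\pi i}\int e^{d\cdot s}\,\Phi_g(x_0-s)\,\mathrm ds,
\]
where the integral runs upwards over one period $2\pi i$ in $\Re s>0$. Fix $0<s_1<\sigma_0^2/8$ and a small $\delta\in(0,\pi/4)$. Deform the contour into the two segments
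\[
s=\sigma_*^2+re^{\pm i(\pi/2+\delta)},\qquad 0\leq r\leq s_1,
\]
continued vertically to $\Im s=\pm\pi$. Choose first $\delta$ and then $\varepsilon$ small. The vertical parts then lie in a fixed compact subset of the domain of Proposition~\ref{prop:P2}, on which $\Re s\leq-c$. They contribute at most $C^g(2g)!\,e^{-cd}$. Relative to $Q_gd^{\nu-1}e^{\nu f(\theta)}/\Gamma(\nu)$, this is at most
\[
d\,e^{-cd}(C\nu/d)^\nu\leq d\,e^{-cd}.
\]

\smallskip
\emph{Step 2. The saddle point.} On the segments put $s=\sigma_*^2\zeta$. By \eqref{Phig}, their contribution is
\begin{equation}\label{main}
Q_g\,\beta\,\theta^{2-2\nu}e^{\nu(1+f(\theta))}\cdot\frac{1}{2\pi i}\int e^{\nu\Psi(\zeta)}\Lambda_g(\zeta)\,\mathrm d\zeta ,
\end{equation}
where $\zeta=1+re^{\pm i(\pi/2+\delta)}$ with $r\leq s_1/\sigma_*^2$, and
\[
\Lambda_g(\zeta)=\Lambda(\sigma_*)+O\bigl(\theta r+\theta\nu^{-1/2}\bigr).
\]
Let $\Psi_0(\zeta)=\zeta-1-\log\zeta$. Along a ray of angle $\varphi=\pm(\pi/2+\delta)$,
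\[
\frac{\mathrm d}{\mathrm dr}\Re\Psi_0=\frac{r(\cos2\varphi+r\cos\varphi)}{|\zeta|^2},
\qquad\text{so}\qquad \Re\Psi_0\leq-c\min(r,r^2).
\]
The first three derivatives of $\Psi-\Psi_0$ are $O(\theta)$ on the contour. Hence $\Psi$ satisfies the same upper bound for small $\theta$. Since $\Psi$ and $m\Psi_0$ agree to second order at $\zeta=1$, we also have $\Psi-m\Psi_0=O(\theta r^3)$.

Replacing $e^{\nu\Psi}\Lambda_g$ by $e^{m\nu\Psi_0}\Lambda(\sigma_*)$ therefore changes the integral by at most
\[
C\theta\int_0^\infty\bigl(\nu r^3+r+\nu^{-1/2}\bigr)e^{-c\nu\min(r,r^2)}\,\mathrm dr=O(\theta/\nu).
\]
Extending the rays to infinity costs a further $O(e^{-cd})$.

\smallskip
\emph{Step 3. Evaluation.} Hankel's formula gives
\[
\mathsf H(\xi)\coloneqq\frac{1}{2\pi i}\int e^{\xi\Psi_0}\,\mathrm d\zeta=\frac{\xi^{\xi-1}e^{-\xi}}{\Gamma(\xi)}.
\]
For $\xi\geq1$, Stirling's formula shows that $\mathsf H(\xi)$ is comparable to $\xi^{-1/2}$ and that $\frac{\mathrm d}{\mathrm d\xi}\log(\xi^{1/2}\mathsf H)=O(\xi^{-2})$. Thus $\mathsf H(m\nu)=m^{-1/2}\mathsf H(\nu)(1+O(\theta/\nu))$. The total relative error is $O(\theta\nu^{-1/2})=O(d^{-1/2})$. Since $\theta^{2-2\nu}e^\nu\mathsf H(\nu)=d^{\nu-1}/\Gamma(\nu)$, the expression \eqref{main} equals
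\[
a_g\,d^{\nu-1}e^{\nu f(\theta)}\ell(\theta)\bigl(1+O(d^{-1/2})\bigr).
\]
This is \eqref{uniform}.
\end{proof}

\begin{corollary}[Consequences]
The equivalence \eqref{DFI} holds uniformly for $g=o(d^{1/3})$. For fixed $g\geq1$, the ratio $N_{g-1,d}N_{g+1,d}/N_{g,d}^2$ has a limit determined by \eqref{cg} alone. For instance,
\[
\lim_{d\to\infty}\frac{N_{0,d}\,N_{2,d}}{N_{1,d}^2}=\frac{28}{15\pi}.
\]
\end{corollary}

\begin{proof}
We have $\nu f(\theta)=O(g^{3/2}d^{-1/2})$. The constants $x_0$ and $\kappa$ cancel in the ratio, and $c_2=-\frac{49}{2}c_1^2$.
\end{proof}

\section{Conclusion and outlook}

We have shown that the perturbative solution of Painlev\'e~I governs the Givental sum near a simple critical point, uniformly in the genus (Theorem~\ref{thm:genus}). For the projective plane, this gives the number of curves asymptotically up to a genus proportional to the degree (Theorem~\ref{thm:main}). Two questions remain open.
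\begin{itemize}
\item The range $g>\varepsilon d$ corresponds to points far from $x_0$. There the edge kernels are no longer small, and other actions may compete with $A$. The same information would be needed to decide whether the genus expansion is Borel summable, which we have not proved.
\item Section~\ref{sec:genus} does not use the target variety. For another variety with semisimple quantum cohomology, the missing input is the analogue of Lemmas~\ref{lem:zero} and~\ref{lem:canonical}. Del Pezzo surfaces are the natural next case.
\end{itemize}

\appendix

\section{Proof of Proposition~\ref{prop:RH}}\label{app:RH}

Let $r_k$ be the residue of $(Y_{-,k})_{12}$, and put $\mathsf r=\sum_kr_k\hbar^k$. By \eqref{Yrec}, $r_k$ is a polynomial in $h^{-1}$ and finitely many $t_j$, $j\geq2$. It is homogeneous of degree $-k$ in $(h,t_2,t_3,\dots)$.

We now let finitely many times $t_0,\dots,t_n$ vary near $0$. We form $J$, $Y_\pm$ and $\mathsf r$ from the recentred phase $\widetilde\Theta(w)$, where $w^2=\lambda-2v$. All time derivatives are taken at fixed $\lambda=z^2$. With $\sigma_3=\operatorname{diag}(1,-1)$, define
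\[
\mathsf\Psi=Y_-\,w^{-\sigma_3/2}\begin{pmatrix}1&1\\1&-1\end{pmatrix}e^{\widetilde\Theta\sigma_3/\hbar}.
\]

\paragraph{Step 1. Polynomial Lax matrices.}
The function $\xi=(\frac32\widetilde\Theta)^{2/3}$ is holomorphic in $\lambda$ near $2v$, with a simple zero there. By \eqref{J} and $Y_-=Y_+J$,
\[
\mathsf\Psi=Y_+\Bigl(\frac{\xi}{w^2}\Bigr)^{\sigma_3/4}\mathsf A,\qquad
\mathsf A=\xi^{-\sigma_3/4}\begin{pmatrix}\mathsf a(s)&\mathsf a(-s)\\ \mathsf b(s)&-\mathsf b(-s)\end{pmatrix}e^{\widetilde\Theta\sigma_3/\hbar},\qquad s=\frac{\hbar}{\widetilde\Theta}.
\]
The matrix $\mathsf A$ depends only on $\xi$ and $\hbar$. It is the formal solution of the Airy system $\hbar\partial_\xi\mathsf A=\left(\begin{smallmatrix}0&1\\ \xi&0\end{smallmatrix}\right)\mathsf A$.

It follows that each $\hbar$-coefficient of $\hbar\,\partial_k\mathsf\Psi\cdot\mathsf\Psi^{-1}$ is holomorphic at $\lambda=2v$. By the definition of $\mathsf\Psi$, it is also a Laurent polynomial in $w^2$, of degree bounded independently of the order in $\hbar$. Hence $\hbar\,\partial_k\mathsf\Psi\cdot\mathsf\Psi^{-1}$ is a polynomial in $\lambda$.

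\paragraph{Step 2. The KdV equations.}
We use the dressing argument of \cite{SW}. Since $\widetilde\Theta=\Theta+O(1/z)$, we have expansions
\[
\psi\coloneqq\mathsf\Psi_{12}=z^{-1/2}\bigl(1+O(z^{-1})\bigr)e^{-\Theta/\hbar},\qquad \mathsf\Psi_{22}=-z^{1/2}\bigl(1+O(z^{-1})\bigr)e^{-\Theta/\hbar},
\]
whose coefficients are formal Laurent series in $\hbar$. Let $W$ be the module generated by these two functions over polynomials in $\lambda$ with such coefficients. By Step~1, $W$ is stable under every $\partial_k$. Comparing leading powers of $z$ shows that an element of $W$ of the form $O(z^{-3/2})e^{-\Theta/\hbar}$ is zero.

Write $\psi=z^{-1/2}\mathsf Ke^{-\Theta/\hbar}$ with a pseudodifferential operator $\mathsf K=1+O(\partial_0^{-1})$, and put $L=\mathsf K\hbar^2\partial_0^2\mathsf K^{-1}$. The elements
\[
(L_+-\lambda)\psi,\qquad \hbar\partial_k\psi-\frac{(L^{k+\frac12})_+\psi}{(2k+1)!!}
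\]
of $W$ have the form just described, so they vanish. Thus $L=\hbar^2\partial_0^2+2u$ satisfies the Lax equations in \eqref{KdV}.

The function $\partial_0\widetilde\Theta$ is an odd polynomial in $w$ and equals $-z+O(1/z)$, so it is $-w$. Therefore
\[
\hbar\,\partial_0\log\psi=z-\frac{v+\hbar\,\partial_0\mathsf r}{z}+O(z^{-2}),
\]
and $L\psi=\lambda\psi$ gives $u=v+\hbar\,\partial_0\mathsf r$.

\paragraph{Step 3. Identification.}
If $t_k=0$ for $k\geq1$, then $v=t_0$ and $\widetilde\Theta=w^3/3$. In this case $Y_-=J$ and $\mathsf r=0$, so $u=t_0$. By \eqref{KdV} and $\partial_0^2F_0=v$, the difference $\delta_g=r_{2g-1}-\partial_0F_g$ is therefore annihilated by $\partial_0$.

It is a polynomial in $(1-I_1)^{-1}$ and finitely many $I_j$, $j\geq2$, and
\[
(1-I_1)\,\partial_0=\sum_{j\geq1}I_{j+1}\frac{\partial}{\partial I_j}.
\]
If $I_j$ were the variable of highest index occurring in $\delta_g$, the coefficient of $I_{j+1}$ in $\partial_0\delta_g$ would be nonzero. So $\delta_g$ is constant. Being homogeneous of degree $1-2g\neq0$, it vanishes. \qed

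\section{Proof of Proposition~\ref{prop:WK}}\label{app:WK}

\paragraph{Step 1. The circle through the double turning point.}
Let $\Theta$ be centred with $\|\Theta-\TI\|_2<\eta_1$, where $\eta_1$ is small. Parametrise the circle $|\lambda|=|z_*|^2$ by $z=z_*e^{i\vartheta/2}$, $|\vartheta|\leq\pi$. For $\Theta=\TI$,
\[
|\Theta|^2=\tfrac{4}{225}+\tfrac{2}{15}(1-\cos\vartheta).
\]
For nearby $\Theta$, the function $\log|\Theta|$ is $C^2$-close to this model, and it still has a critical point at $\vartheta=0$. Hence
\begin{equation}\label{gauss}
|\Theta(z)|\geq|\Theta(z_*)|\,e^{c\vartheta^2}.
\end{equation}
The phase has no zero in $0<|z|\leq|z_*|$. The splitting in \eqref{Yrec} is therefore the splitting into negative and nonnegative Fourier modes on this circle.

\paragraph{Step 2. Factorial bounds with the exact rate.}
Let $\|\cdot\|_W$ be the $\ell^1$ norm of the Fourier coefficients. It is submultiplicative, and both Fourier projections are contractions. By \eqref{J}, each entry of $J_k$ is $O(\Gamma(k)|A|^{-k})$ times a function $\phi=z^j(\Theta(z_*)/\Theta(z))^k$ with $|j|\leq1$. By \eqref{gauss},
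\[
|\phi|\leq Ce^{-ck\vartheta^2},\qquad |\partial_\vartheta\phi|\leq C(1+k|\vartheta|)e^{-ck\vartheta^2}.
\]
The inequality $\|\phi\|_W\leq C\|\phi\|_{L^2}+C\|\phi\|_{L^2}^{1/2}\|\partial_\vartheta\phi\|_{L^2}^{1/2}$ gives $\|\phi\|_W\leq C$. Hence $\|J_k\|_W\leq C\,\Gamma(k)|A|^{-k}$. Since
\begin{equation}\label{conv}
\sum_{j=1}^{k-1}\Gamma(j)\Gamma(k-j)\leq3\,\Gamma(k-1)=\frac{3\,\Gamma(k)}{k-1},
\end{equation}
induction in \eqref{Yrec} gives $\|Y_{+,k}\|_W\leq C'\,\Gamma(k)|A|^{-k}$, uniformly in $\Theta$. Indeed, the inductive step holds for all $k$ beyond a threshold independent of $C'\geq2C$, and $C'$ can be chosen to cover the remaining values.

\paragraph{Step 3. The first derivative.}
Take $k=2g-1$ and integrate the $(1,2)$-entry of \eqref{Yrec} over the circle. Proposition~\ref{prop:RH} and \eqref{conv} give
\[
\partial_0F_g=\frac{\alpha_k}{2\pi i}\oint\frac{\mathrm d\lambda}{z\,\Theta(z)^k}+O\bigl(\Gamma(k-1)|A|^{-k}\bigr).
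\]
By \eqref{gauss}, Laplace's method applies uniformly at $z_*$. The first term equals
\[
\frac{\alpha_k}{\pi}\,\Theta(z_*)^{-k}\Bigl(\frac{2\pi\,\Theta(z_*)}{-k\,\Theta''(z_*)}\Bigr)^{1/2}\bigl(1+O(1/k)\bigr).
\]
Therefore
\begin{equation}\label{d0F}
\partial_0F_g=\Gamma\bigl(2g-\tfrac32\bigr)A^{\frac32-2g}\bigl(S_1+O(g^{-1/2})\bigr),\qquad S_1=\frac{1}{2\pi^{3/2}\sqrt{-\Theta''(z_*)}}.
\end{equation}
By recentring, \eqref{d0F} holds on a $\|\cdot\|_4$-ball about $\TI$, with $S_1$ evaluated at $\widetilde\Theta$.

\paragraph{Step 4. Integration in $t_0$.}
Write $\Theta_s=\Theta+sz$, which amounts to decreasing $t_0$ by $s$. Then
\begin{equation}\label{integ}
F_g(\Theta)=F_g(\Theta_{s_0})+\int_0^{s_0}\partial_0F_g(\Theta_s)\,\mathrm ds .
\end{equation}
By \eqref{dA}, $\partial_s\log A(\Theta_s)=15/2$ at $\Theta=\TI$, $s=0$. Fix $s_0>0$ so small that, for $\|\Theta-\TI\|_4<s_0$ and $0\leq s\leq s_0$, the recentred phases stay within $\eta_1/2$ of $\TI$ and $\Re\,\partial_s\log A(\Theta_s)\geq1$. Insert \eqref{d0F} and integrate its main term by parts. The integral in \eqref{integ} becomes
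\[
\Gamma\bigl(2g-\tfrac52\bigr)A^{\frac52-2g}\bigl(S+O(g^{-1/2})\bigr),\qquad S=\frac{S_1}{\partial_sA(\Theta_s)|_{s=0}}.
\]
For centred $\Theta$ the denominator is $2z_*$, which gives the stated value of $S$.

\paragraph{Step 5. The boundary term.}
Let $\|\Theta-\TI\|_4<\eta\leq s_0$. The recentring of $\TI+s_0z$ is $h'w^3/3-w^5/5$ with $h'>0$, and that of $\Theta_{s_0}$ lies within $C\eta$ of it. In the latter, replace $h$ and every $t_k$, $k\geq2$, by its modulus. The resulting phase $\Theta^+$ still lies within $C\eta$ of $h'w^3/3-w^5/5$. If $\eta$ is small compared with $s_0$, it follows that
\[
A(\Theta^+)\geq e^{s_0/2}|A(\Theta)|.
\]
By \eqref{vertex}, $|F_g(\Theta_{s_0})|\leq F_g(\Theta^+)$, and all the $\partial_kF_g(\Theta^+)$ are nonnegative. At $\Theta^+$, the string and dilaton equations give
\[
h\,\partial_0F_g=\sum_{k\geq1}t_{k+1}\partial_kF_g\geq t_2\,\partial_1F_g,\qquad h\,\partial_1F_g=(2g-2)F_g+\sum_{k\geq2}t_k\partial_kF_g\geq F_g .
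\]
Thus $|F_g(\Theta_{s_0})|\leq C\,\partial_0F_g(\Theta^+)$. By \eqref{d0F}, this is exponentially smaller in $g$ than $\Gamma(2g-\frac52)|A(\Theta)|^{-2g}$, which completes the proof. \qed

\section{Proof of Lemma~\ref{lem:graphs}}\label{app:graphs}

Fix the number $V$ of vertices, with $2\leq V\leq E+1$, and label them. Counting pairings of half-edges shows that the sum is at most
\begin{equation}\label{pairings}
\frac{(2E-1)!!}{V!}\sum_{(g_v,n_v)}\ \prod_v\frac{\Gamma(X_v-\frac12)}{n_v!}.
\end{equation}
Here the pairs are stable, $n_v\geq1$, $\sum_vn_v=2E$ and $\sum_vX_v=X$.

Put $m_v=n_v-2$ if $g_v=0$, and $m_v=n_v$ otherwise. Put $k_v=X_v-m_v$. Then $m_v\geq1$ and $k_v=\max(2g_v-2,0)$. The total $M=\sum_vm_v$ satisfies $E-V\leq M\leq2E$, and
\[
\frac{\Gamma(X_v-\frac12)}{n_v!}\leq C\,X_v^{-3/2}\binom{X_v}{m_v}k_v!\,.
\]

Let $Y\geq1$ be the sum of the $X_v$ over all vertices except one for which $X_v$ is largest. Then
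\[
\prod_vX_v^{-3/2}\leq\Bigl(\frac VX\Bigr)^{3/2}\Bigl(\frac VY\Bigr)^{3/2}.
\]
The product $\prod_v\binom{X_v}{m_v}$ counts certain $M$-element subsets of a set with $X$ elements. Each of them meets a given subset with $Y$ elements, because every $m_v$ is positive. So this product is at most $Y\binom{X-1}{M-1}=\frac{YM}{X}\binom XM$. Altogether,
\[
\prod_v\frac{\Gamma(X_v-\frac12)}{n_v!}\leq C^E\,\frac{X!}{X^{5/2}}\cdot\frac{1}{M!}\cdot\frac{\prod_vk_v!}{(X-M)!}.
\]

There are at most $2^{2E+V}$ choices for the valences and for the set of vertices of genus $0$. These choices fix $M$, and the remaining genera are determined by the $k_v$. The inequality $\sum_{j=0}^kj!\,(k-j)!\leq3\,k!$ gives
\[
\sum_{k_1+\dots+k_V=X-M}\ \prod_vk_v!\leq3^V(X-M)!\,.
\]
Finally, $(2E-1)!!\leq2^E(V+M)!\leq C^E\,V!\,M!$ and $X!\,X^{-5/2}\leq C\,\Gamma(X-\frac12)/X$. Inserting these bounds in \eqref{pairings} and summing over $V$ proves the lemma. \qed

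\end{document}
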